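# The optimal exponent for covering Irr(Sₙ) by tensor products

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tensor product of irreducible representations of $S_n$ or $A_n$ contains every irreducible as soon as its dimension is at least $(n!)^{2+o(1)}$. The factors may be distinct and arbitrarily many. For $S_n$ the exponent 2 is optimal, even for tensor powers. We also show that three uniformly random irreducibles of $S_n$ suffice, so almost all Kronecker coefficients are positive.

## 1. Introduction

A complex representation of a finite group *covers* if it contains every irreducible representation. Write $S^\lambda$ for the irreducible $S_n$-module indexed by $\lambda\vdash n$, $\chi^\lambda$ for its character and $d_\lambda$ for its dimension.

### Previous results

Sellke [Se] proved two covering theorems, with unspecified absolute constants $C$ and $k$.

1. If $d_\lambda>1$ and $t\ge Cn\log n/\log d_\lambda$, then $(S^\lambda)^{\otimes t}$ covers.
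2. A product of $k$ arbitrarily coupled Plancherel or uniformly random irreducibles covers with probability $1-o(1)$.

He asked whether almost all Kronecker coefficients are positive.

Liebeck, Shalev and Tiep [LST] extended the first theorem to $A_n$. They also record Gill's conjecture: there is an absolute $C$ such that, in every nonabelian finite simple group $G$, any tensor product of irreducibles of total dimension at least $|G|^C$ covers. Larsen and Tiep [LT, Theorem 8.5] proved this for groups of Lie type. To my knowledge it was open for $A_n$ and $S_n$, with any constant.

Miller [Mi] showed that $t=n-1$ always suffices in the first theorem when $n>4$. Exact covering numbers are known for certain two-row shapes and hooks [KV]. Tensor cubes of staircases cover [HR], and a recent preprint [OAI] proves Saxl's conjecture that their squares do. Slonim [Sl] obtains asymptotics, and hence positivity, for Kronecker coefficients of three squares, three staircases, or three partitions of dimension at least $\sqrt{n!}\,e^{-O(\sqrt n)}$. The last class includes typical partitions for Plancherel measure, but not for uniform measure.

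### New results

**Theorem A.** *Let $\varepsilon>0$, $n\ge n_0(\varepsilon)$, and $G\in\{S_n,A_n\}$. If $V_1,\dots,V_t$ are any number of irreducible $G$-modules with*
$$\prod_i\dim V_i\ge |G|^{2+\varepsilon},$$
*then $V_1\otimes\cdots\otimes V_t$ covers. For $S_n$, the number $2$ cannot be lowered, even if all the $V_i$ are equal.*

**Corollary B.** *(i) Let $\operatorname{cn}(\lambda)$ be the least $t$ such that $(S^\lambda)^{\otimes t}$ covers. Then*
$$\lim_{n\to\infty}\ \max_{\lambda\vdash n,\ d_\lambda>1}\ \operatorname{cn}(\lambda)\,\frac{\log d_\lambda}{n\log n}=2 .$$
*(ii) Gill's conjecture holds for all nonabelian finite simple groups.*

Much less is needed for shapes without long rows or columns. Put $L(\lambda)=\lambda_1+\lambda_1'$.

**Theorem C.** *There is an absolute constant $C$ such that, for $n\ge2$ and $\lambda^1,\dots,\lambda^t\vdash n$, the product $\bigotimes_i S^{\lambda^i}$ covers whenever*
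$$\prod_{i=1}^t\frac{n}{L(\lambda^i)}\ge C^t\,n\log n .$$

This is sharp up to a factor $O(1)^t\log n$; see Section 6.

**Corollary D.** *There is an absolute $c>0$ such that $S^\lambda\otimes S^\mu\otimes S^\nu$ covers whenever $L(\lambda)L(\mu)L(\nu)\le cn^2/\log n$. In particular the Kronecker coefficient $g(\lambda,\mu,\nu)$ is then positive. Sellke's second theorem holds with the optimal value $k=3$, and almost all Kronecker coefficients are positive.*

### Method

We average Young symmetrizers, following Féray and Śniady [FS], and write the averages as moments of fermionic Gaussian matrices. A fermionic tree expansion, a technique from constructive field theory [BK, AR], then gives a covering criterion resembling the Lovász local lemma (Sections 2–3). Sections 4–5 reduce Theorem A to this criterion.

All asymptotic estimates are uniform in the representations involved. We write $(m)_s=m(m-1)\cdots(m-s+1)$ and use $(m)_s\ge(m/e)^s$.

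## 2. A local criterion

Let $\mathcal F(V)$ be the span of the matrix coefficients of $V$. We use three standard facts.

- $\mathcal F(V)\mathcal F(V')\subseteq\mathcal F(V\otimes V')$.
- If $f\in\mathcal F(V)$ and $\sum_\sigma f(\sigma)\overline{\chi(\sigma)}\neq0$ for an irreducible character $\chi$, then $\chi$ occurs in $V$.
- $V$ covers if and only if $\mathcal F(V)$ contains the indicator $\delta_e$ of the identity.

A *diagram* $D$ of size $n$ is a union of Young diagrams $\mu^1,\mu^2,\dots$ of total size $n$, placed block-diagonally in $[n]^2$. These *components* share no rows or columns. Put
$$V_D=\operatorname{Ind}^{S_n}(S^{\mu^1}\boxtimes S^{\mu^2}\boxtimes\cdots).$$
Its dimension is the number of standard fillings of $D$.

For a bijection $T:[n]\to D$, written $T(x)=(r_x,c_x)$, define
$$Y_T(\sigma)=\det\Big(\mathbf 1\big[T(z)=(r_{\sigma x},c_x)\big]\Big)_{x,z\in[n]}.\tag{1}$$
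This equals $\operatorname{sgn}\pi$ if $\sigma=\rho\pi$ with $\rho$ preserving the rows of $T$ and $\pi$ preserving its columns. Otherwise it is zero. Thus $\sum Y_T(\sigma)\sigma$ is the product of the Young symmetrizers of the components, and generates a left ideal isomorphic to the self-dual module $V_D$. Hence $Y_T\in\mathcal F(V_D)$, and $Y_T(e)=1$.

A *block* $b$ is a nonempty union of columns of $D$. Let $L_b$ be the maximum, over components $\mu$, of the number of rows plus the number of columns met by $b\cap\mu$. Put $w_b=L_b/|b|$. Then
$$2/n\le w_b\le2,\qquad\text{and}\qquad w_b\ge 2/\sqrt n\ \text{ if $D$ has one component}.\tag{2}$$
The last bound holds because then $|b|\le L_b^2/4$.

A *labelling* is a partition of $D$ into blocks, together with a map $x\mapsto b(x)$ on $[n]$ taking each block $b$ as a value exactly $|b|$ times. It determines weights $w(x)=w_{b(x)}$ and a function
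$$f=\text{the average of }Y_T\text{ over all }T\text{ with }T(x)\in b(x)\text{ for every }x .$$
We have $f\in\mathcal F(V_D)$. For a Young diagram $\nu$ with a single block, $f$ is a class function, so $f=\chi^\nu/d_\nu$.

**Proposition 1.** *There is an absolute constant $C$ with the following property. Let $n\ge2$ and $t\ge1$. Let $D_0,\dots,D_t$ be labelled diagrams of size $n$, with weights $w_i$ and functions $f_i$. If*
$$\prod_{i=1}^t w_i(x)\le\frac1{C^t n\log n}\qquad\text{for all }x\in[n],$$
*then*
$$\sum_{\sigma\in S_n}\ \prod_{i=0}^t f_i(\sigma)\ \ge\ 2^{-(t+1)n}.$$
*In particular, taking $f_0=\chi^\nu/d_\nu$ shows that $\bigotimes_{i=1}^tV_{D_i}$ covers.*

Theorem C is the case of Young diagrams with one block each. Its case $t=3$ is the first assertion of Corollary D. Under both uniform and Plancherel measure, $L(\lambda)=O(\sqrt n\log n)$ with probability $1-o(1)$ [EL, VK]. So three samples cover with probability $1-o(1)$, under any coupling. Two independent samples are distinct with probability $1-o(1)$, and their product then misses the trivial module. This proves Corollary D.

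## 3. Proof of Proposition 1

In this section, cycles have length at least two.

### 3.1. A fermionic formula

Take anticommuting generators $\psi_u,\bar\psi_u$ for $u\in D$, and set them to zero for $u\notin D$. The Gaussian functional on this Grassmann algebra is given by
$$\langle\psi_{u_1}\bar\psi_{v_1}\cdots\psi_{u_k}\bar\psi_{v_k}\rangle=\det(\delta_{u_jv_l}).$$
It vanishes on monomials with unequal numbers of $\psi$'s and $\bar\psi$'s. Fixed points of $\sigma$ give rows of the identity matrix in (1). Therefore
$$Y_T(\sigma)=\Big\langle\prod_{x\in\operatorname{supp}\sigma}\psi_{(r_x,c_x)}\bar\psi_{(r_{\sigma x},c_x)}\Big\rangle .$$

For a block $b$, define $n\times n$ matrices
$$(\Psi_b)_{rc}=\mathbf 1_b(r,c)\psi_{(r,c)},\qquad(\bar\Psi_b)_{cr}=\mathbf 1_b(r,c)\bar\psi_{(r,c)},\qquad W_b=|b|^{-1}\Psi_b\bar\Psi_b .$$
For a cycle $\gamma=(x_1\cdots x_k)$, put $\xi_\gamma=\operatorname{tr}(W_{b(x_1)}\cdots W_{b(x_k)})$. Let $s_b(\sigma)$ count the points of label $b$ moved by $\sigma$. Then
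$$f(\sigma)=\prod_b\frac{|b|^{s_b(\sigma)}}{(|b|)_{s_b(\sigma)}}\ \Big\langle\prod_{\gamma\text{ cycle of }\sigma}\xi_\gamma\Big\rangle.\tag{3}$$
Indeed, $T$ restricts to a uniform label-respecting injection of $\operatorname{supp}\sigma$. Noninjective maps may be added to the sum because $\psi_u^2=0$. Finally, $(r_{\sigma x},c_x)$ lies in $D$ exactly when it lies in $b(x)$, since blocks are unions of columns.

### 3.2. A norm bound

Use separate generators for each diagram $D_i$. We also need replicas $\psi_u^\gamma,\bar\psi_u^\gamma$, with $\gamma$ in a finite set $\Gamma$. For a real symmetric matrix $U$ indexed by $\Gamma$, let $\langle\cdot\rangle_U$ be the Gaussian functional with covariance $\langle\psi_u^\gamma\bar\psi_v^{\gamma'}\rangle_U=U_{\gamma\gamma'}\delta_{uv}$.

A *syllable* of label $b$ is a matrix
$$|b|^{-1}\alpha\,\Psi_b^\gamma\,\beta\,\bar\Psi_b^{\gamma'}\alpha',$$
where $\alpha,\beta,\alpha'$ are diagonal unitary matrices of scalars. Its two *letters* are $\Psi_b^\gamma$ and $\bar\Psi_b^{\gamma'}$.

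**Lemma 2.** *Suppose $U$ is positive semidefinite with unit diagonal. The Grassmann algebra has a submultiplicative seminorm such that $|\langle F\rangle_U|\le\|F\|$ for all $F$, and*
$$\|\operatorname{tr}(W_1\cdots W_k)\|\le 8^k\prod_{j\ne j_0}w_{b_j}$$
*for all syllables $W_j$ of labels $b_j$ and every index $j_0$.*

*Proof.* First let $A=(A_{rc})$ be a $p\times q$ array of operators on a finite-dimensional Hilbert space satisfying the canonical anticommutation relations (CAR). We claim
$$\|A\|^2\le p+q.\tag{4}$$
The operators $E_{cc'}=\sum_rA_{rc}^*A_{rc'}$ represent $\mathfrak{gl}_q$, with all weights in $[0,p]^q$, and $A^*A=\sum e_{cc'}\otimes E_{cc'}$. Let $\mathfrak{gl}_q$ act on the first factor by the dual of the standard representation. The Casimir element $\mathcal C=\sum E_{cc'}E_{c'c}$ acts on the tensor product as $q+1\otimes\mathcal C-2A^*A$. Its value at highest weight $\kappa$ is $\sum_j\kappa_j(\kappa_j+q+1-2j)$. Tensoring with the dual standard representation replaces $\kappa$ by weights $\kappa-e_j$. So the eigenvalues of $A^*A$ have the form $\kappa_j+q-j$, proving (4).

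The bound persists if some entries of $A$ are replaced by zero. To see this, multiply those entries by independent random signs, which preserves the CAR, and average.

Write $U_{\gamma\gamma'}=(v_\gamma,v_{\gamma'})$ with real unit vectors. Take orthonormal vectors $e_u$, indexed by one copy of $[n]^2$ for each diagram. On a fermionic Fock space with two independent families $A(v),A'(v)$ of annihilation operators, set
$$\psi^\gamma_u\mapsto A(v_\gamma\otimes e_u)+A'(v_\gamma\otimes e_u)^*,\qquad
\bar\psi^\gamma_u\mapsto A(v_\gamma\otimes e_u)^*-A'(v_\gamma\otimes e_u).$$
All these operators anticommute, so this represents the Grassmann algebra. By Wick's theorem the vacuum expectation is $\langle\cdot\rangle_U$. We use the operator norm.

Each letter is block diagonal over the components of its diagram. By (4) it has norm at most $2\sqrt{L_b}$, so a syllable has norm at most $4w_b$.

Entries of syllables are even, so we may rotate the trace and assume $j_0=1$. Put $b=b_1$ and absorb the outer diagonal matrices into the product $M$ of the other syllables. The trace becomes
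$$|b|^{-1}\operatorname{tr}(\Psi\beta\bar\Psi M)=-|b|^{-1}\sum_c\beta_c\,(\bar\Psi M\Psi)_{cc}.$$
If column $c$ of $b$ has height $h$, then row $c$ of $\bar\Psi$ and column $c$ of $\Psi$ each have norm at most $2\sqrt{h+1}$, by (4). That summand has norm at most $8h\|M\|$. Hence the trace has norm at most $8\|M\|$. ∎

Suppose $\sigma$ moves $s$ points, and choose any *root* in each of its cycles. Lemma 2 and (3) give
$$|f(\sigma)|\le(8e)^s\prod_{x\in\operatorname{supp}\sigma,\ x\text{ not a root}}w(x).\tag{5}$$
For a balanced Young diagram with one block, this recovers the Moore–Russell character bound recently proved by Teyssier [Te]. Absolute bounds alone do not give Proposition 1, so we next exploit cancellation.

### 3.3. The tree expansion

Put $\Xi_\gamma=\prod_{i=0}^t\xi_{\gamma,i}$, where $\xi_{\gamma,i}$ belongs to $D_i$. By hypothesis and (2),
$$\omega:=n\max_x\prod_{i=0}^tw_i(x)\le \frac{2}{C^t\log n}.$$
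Fix $\sigma\ne e$ and let $\Gamma$ be its set of cycles. Write each $\Xi_\gamma$ in its own replica $\gamma$. For $U$ with unit diagonal, put $F(U)=\langle\prod_\gamma\Xi_\gamma\rangle_U$. This is a polynomial whose value at the all-ones matrix is the unreplicated moment.

The Brydges–Kennedy–Abdesselam–Rivasseau formula [BK, AR] states that this value equals
$$\sum_{\mathcal T\text{ forest on }\Gamma}\ \int_{[0,1]^{\mathcal T}}\Big(\prod_{\{\gamma,\gamma'\}\in\mathcal T}\frac{\partial}{\partial U_{\gamma\gamma'}}\Big)F\big(U^{\mathcal T}(z)\big)\,dz .$$
Here an off-diagonal entry of $U^{\mathcal T}(z)$ is the minimum of $z$ along the path joining the two vertices, or zero if there is no path. These matrices are positive semidefinite.

Let $\kappa(\sigma)$ be the part of this sum coming from spanning trees. The term of a forest factors over its trees, so
$$\Big\langle\prod_\gamma\Xi_\gamma\Big\rangle=\sum\prod_j\kappa(\sigma_j).\tag{6}$$
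The sum runs over unordered factorizations of $\sigma$ into nontrivial permutations with disjoint supports.

By Wick's rule, $\partial/\partial U_{\gamma\gamma'}$ is the sum over *contractions* of a letter $\Psi_b$ in one of these two cycles with a letter $\bar\Psi_b$ in the other. Both letters must belong to the same block of the same diagram. Thus $\kappa(\sigma)$ is a sum over *linkings*: sets of contractions that use each letter at most once and form a spanning tree on $\Gamma$.

Perform the contractions of a linking one at a time. Since they form a tree, each joins two different traces. Contracting $\Psi$ with $\bar\Psi$ has the effect
$$\operatorname{tr}(\Psi\beta\bar\Psi'M)\operatorname{tr}(\Psi'\beta'\bar\Psi M')\ \longmapsto\ \pm\sum_{(r,c)\in b}(\beta\bar\Psi'M)_{cr}(M'\Psi'\beta')_{rc}.\tag{7}$$

Each column of $b$ is an interval, so $\mathbf 1_b(r,c)=\mathbf 1[r\le p_c]-\mathbf 1[r\le p'_c]$ for some integers $0\le p_c,p_c'\le n$. Also
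$$\mathbf 1[r\le p]=\int_0^1\Big(\sum_{j=0}^ne^{-2\pi \mathrm ij\vartheta}\Big)e^{-2\pi \mathrm ir\vartheta}e^{2\pi \mathrm ip\vartheta}\,d\vartheta .$$
The Dirichlet kernel has $L^1$ norm $O(\log n)$. Hence $\mathbf 1_b(r,c)=\int\alpha''_r\beta''_c\,d\mathfrak m$, where $|\alpha''_r|=|\beta''_c|=1$ and $\mathfrak m$ has total variation at most some $\Lambda$ with $1\le\Lambda=O(\log n)$. The right side of (7) is therefore
$$\pm\int\operatorname{tr}\big(\Psi'\beta'\beta''\beta\,\bar\Psi'M\alpha''M'\big)\,d\mathfrak m .$$
So a contraction merges two traces and replaces two syllables of label $b$ by one. After normalizing the syllables, its cost is a factor $\Lambda/|b|$.

Fix $x_0\in\operatorname{supp}\sigma$. Root the tree at the cycle containing $x_0$, and call $x_0$ the root of that cycle. The root of any other cycle is the point carrying the letter contracted with its parent.

After all contractions, each trace in diagram $D_i$ comes from a subtree of cycles. Each contraction in that subtree removed one syllable with the label of the child's root. The remaining labels are therefore those of the non-root points of the subtree, together with the label of the root of its top cycle. Apply Lemma 2, omitting this last label. If $\sigma$ moves $s$ points and has $\ell$ cycles, the linking contributes at most
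$$8^{(t+1)s}\,(\omega/n)^{s-\ell}\prod_{\text{contractions}}\frac{\Lambda}{|b|}\tag{8}$$
to $|\kappa(\sigma)|$.

### 3.4. A zero-free polydisc

Introduce a variable $\theta_b$ for every block of every $D_i$. Put $\theta^\sigma=\prod_b\theta_b^{s_b(\sigma)}$ and
$$Z(\theta)=\sum_{\sigma\in S_n}\theta^\sigma\Big\langle\prod_{\gamma\text{ cycle of }\sigma}\Xi_\gamma\Big\rangle .$$
Then $Z(0)=1$, and $Z$ has degree at most $|b|$ in $\theta_b$. We show that $Z(\theta)\neq0$ when all $|\theta_b|\le4$.

For nonempty $X\subseteq[n]$, let $\zeta(X)=\sum_{\operatorname{supp}\sigma=X}\theta^\sigma\kappa(\sigma)$. We claim
$$\sum_{X\ni x_0}2^{|X|}|\zeta(X)|\le1\qquad\text{for every }x_0.\tag{9}$$

Put $K=2\cdot32^{t+1}$, and give a linked permutation the weight $K^s(\omega/n)^{s-\ell}\prod\Lambda/|b|$. By (8), it suffices to bound the total weight of linked permutations rooted at $x_0$. Let $\Sigma_d$ be the maximum over $x_0$ of this total, restricted to trees with at most $d$ levels. Set $\Sigma_0=0$.

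There are at most $n^{k-1}$ choices for a top cycle of length $k$. Each of its $2(t+1)k$ letters is either unused or attached to one rooted subtree. For a letter of label $b$, there are at most $|b|$ choices for the root of that subtree, and the root determines the other contracted letter. This cancels the factor $1/|b|$. Ignoring disjointness gives
$$\Sigma_d\le\sum_{k\ge2}K^k\omega^{k-1}(1+\Lambda\Sigma_{d-1})^{2(t+1)k}.$$
If $\Sigma_{d-1}\le1/(2(t+1)\Lambda)$, then
$$\Sigma_d\le\sum_{k\ge2}(eK)^k\omega^{k-1}\le2(eK)^2\omega\le\frac1{2(t+1)\Lambda},$$
provided the absolute constant $C$ is large enough. This proves (9).

We now use the standard polymer induction (cf. [GK]). For $I\subseteq[n]$, let $Z_I$ be the sum of $\prod_j\zeta(X_j)$ over families of disjoint nonempty subsets of $I$. Then $Z_\varnothing=1$, and $Z_{[n]}=Z(\theta)$ by (6). For $x\in I$,
$$Z_I=Z_{I\setminus x}+\sum_{x\in X\subseteq I}\zeta(X)Z_{I\setminus X}.$$
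We show by induction on $|I|$ that $|Z_I|\ge\frac12|Z_{I\setminus x}|>0$. The inductive hypothesis gives $|Z_{I\setminus X}|\le2^{|X|-1}|Z_{I\setminus x}|$, and (9) completes the step. Hence $Z(\theta)\neq0$.

### 3.5. Restoring the normalization

On polynomials of degree at most $m$, define the linear functional $\mathcal L_m(\theta^s)=m^s/(m)_s$. If such a polynomial $P$ has no zero in $|\theta|\le4$, then
$$|\mathcal L_mP|\ge2^{-m}|P(0)|.\tag{10}$$
Indeed, write $P=P(0)\prod_{j=1}^m(1+z_j\theta)$ with $|z_j|\le1/4$. The quantity $\mathcal L_mP/P(0)$ is symmetric and multi-affine in the $z_j$. By the Grace–Walsh–Szegő coincidence theorem [RS], it equals its value at some point $z_1=\dots=z_m=z$ with $|z|\le1/4$. That value is $\sum_{s\le m}(mz)^s/s!$. Its modulus is at least
$$e^{-m/4}-4^{-m-1}e^m\ge\tfrac34e^{-m/4}\ge2^{-m}.$$

By (3), the sum in Proposition 1 is obtained from $Z$ by applying $\mathcal L_{|b|}$ in each variable $\theta_b$. By (10), each application preserves zero-freeness in the remaining variables. The final result has modulus at least $2^{-\sum|b|}=2^{-(t+1)n}$.

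The same bound applies to $Z(u\theta)$ for $0\le u\le1$. The result is real, continuous in $u$, and equal to $1$ at $u=0$. It is therefore positive at $u=1$. ∎

## 4. Boundedly many factors

Put $a(V)=\log\dim V/(n\log n)$ and $B=(1+\log_2n)^2$.

**Lemma 3.** *Every diagram $D$ of size $n$ has a partition into at most $B$ blocks with*
$$\prod_bw_b^{|b|}\le(8B)^n/\dim V_D=n^{o(n)}/\dim V_D .$$

*Proof.* In each component, group the columns by $\lfloor\log_2(\text{height})\rfloor$. Each resulting piece $P$ is a Young diagram, say with $p$ rows and $q$ columns. It has $|P|\ge pq/2$ boxes and at most $\min(p,q)^{|P|}$ standard fillings.

Form blocks by uniting pieces with the same pair $(\lfloor\log_2p\rfloor,\lfloor\log_2q\rfloor)$. A block contains at most one piece of each component, so $L_b\le4\max(p,q)$ for each of its pieces. The multinomial coefficient $n!/\prod|P|!$ is at most $\prod(n/|P|)^{|P|}$. Hence
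$$\dim V_D\le\prod_P\Big(\frac{n\min(p,q)}{|P|}\Big)^{|P|}\le\prod_b\Big(\frac{8n}{L_b}\Big)^{|b|}.$$
Finally, $\prod_b(n/|b|)^{|b|}\le B^n$ by concavity of the logarithm. ∎

If $\lambda=\lambda'$, the restriction of $S^\lambda$ to $A_n$ splits into two irreducible *halves*. For $G\in\{S_n,A_n\}$, call a $G$-module *admissible* if it is the restriction of some $V_D$ or, when $G=A_n$, such a half. All irreducibles are admissible.

**Proposition 4.** *Fix $t$ and $\varepsilon>0$, and let $n$ be large. If $V_1,\dots,V_t$ are admissible and $\sum a(V_i)\ge2+\varepsilon$, then $\bigotimes V_i$ covers. For irreducible $S_n$-modules, $\sum a(V_i)\ge\frac32+\varepsilon$ suffices.*

*Proof.* Let $D_i$ be the diagram of $V_i$, with the blocks of Lemma 3. Put $v_i(x)=-\log w_i(x)$ and $v=\sum_iv_i$. The average of $v$ is at least $(2+\varepsilon-o(1))\log n$. By (2), each $v_i$ takes values in an interval of length $\log n$.

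Choose the labellings to minimize $\sum_xv(x)^2$. If $v(x)-v(y)>\log n$, some $i$ has $0<v_i(x)-v_i(y)\le\log n$. Swapping the $i$-th labels of $x$ and $y$ would then lower the sum of squares. So $v$ varies by at most $\log n$, and
$$\prod_iw_i(x)\le n^{-1-\varepsilon/2}\qquad\text{for all }x.$$
Proposition 1 now settles $G=S_n$. For irreducible modules the intervals have length $\frac12\log n$, which gives the last assertion.

Now let $G=A_n$ and $F=\prod_{i=1}^tf_i$. Averaging Proposition 1 for $\nu$ and $\nu'$ gives
$$\sum_{\sigma\in A_n}F(\sigma)\chi^\nu(\sigma)/d_\nu\ge2^{-(t+1)n}\qquad(\nu\vdash n).\tag{11}$$
It remains to show that passing to halves changes this sum negligibly.

Let $\Omega$ be the set of permutations with at most $B$ fixed points. Consider any labelled diagram with the blocks of Lemma 3. In (5), choose a root of largest weight in each cycle. Since $1/n\le w/2\le1$, we get
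$$|f(\sigma)|\le n^{o(n)}\prod_{x\in[n]}w(x)^{1/2}\le n^{o(n)}(\dim V_D)^{-1/2}\qquad(\sigma\in\Omega).\tag{12}$$
For a Young diagram $\nu$, averaging over all labellings with these blocks gives
$$|\chi^\nu(\sigma)|\le n^{o(n)}d_\nu^{1/2}\qquad(\sigma\in\Omega).\tag{13}$$

Suppose $V_i$ is a half of $S^\lambda$. Write $f_i(\sigma)=\operatorname{tr}(Q\rho(\sigma))$, where $\rho$ is the unitary action on $S^\lambda$. Let $S$ act as $1$ on $V_i$ and as $-1$ on the other half. Put $g_i(\sigma)=\operatorname{tr}(QS\rho(\sigma))$. Then $f_i+g_i$, restricted to $A_n$, lies in $\mathcal F(V_i)$.

Let $H\le S_n$ be the group preserving the $i$-th labels. Its index is at most $B^n$. Since $f_i$ is invariant under conjugation by $H$, the operator $Q$ commutes with $\rho(H)$. Hence
$$g_i(h\sigma h^{-1})=\operatorname{sgn}(h)g_i(\sigma)\qquad(h\in H).$$
A permutation outside $\Omega$ fixes two points with the same label, so $g_i$ vanishes outside $\Omega$. Also $|g_i(\sigma)|\le\|Q\|_{\rm HS}\|R\|_{\rm HS}$, where
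$$R=\mathbb E_{h\in H}\operatorname{sgn}(h)\rho(h\sigma h^{-1}).$$

To bound $Q$, apply (5) with each cycle rooted at its least element. Build permutations by inserting $1,\dots,n$ in order, and use $nw_i(x)^2\ge4$. This gives
$$\sum_\sigma|f_i(\sigma)|^2\le(8e)^{2n}\prod_{x=1}^n\big(1+(x-1)w_i(x)^2\big)\le n^{n+o(n)}d_\lambda^{-2}.$$
By Schur orthogonality, $\|Q\|_{\rm HS}^2=d_\lambda\,\mathbb E_\sigma|f_i(\sigma)|^2\le n^{o(n)}/d_\lambda$.

To bound $R$ for $\sigma\in\Omega$, let $\sigma_1,\sigma_2$ be independent uniform $S_n$-conjugates of $\sigma$. Their product has density $\sum_\nu\chi^\nu(\sigma)^2\chi^\nu/d_\nu$ with respect to uniform measure. By Cauchy–Schwarz and (13),
$$\|R\|_{\rm HS}^2\le B^{2n}\,\mathbb E|\chi^\lambda(\sigma_1\sigma_2)|\le B^{2n}\Big(\sum_\nu\frac{\chi^\nu(\sigma)^4}{d_\nu^2}\Big)^{1/2}\le n^{o(n)}.$$
Thus $|g_i|\le n^{o(n)}d_\lambda^{-1/2}$, matching (12).

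Put $g_i=0$ for the other factors, and let $F'=\prod(f_i+g_i)\in\mathcal F(\bigotimes V_i)$. Let $\chi$ be an irreducible character of $A_n$, occurring in the restriction of $\chi^\nu$. Outside $\Omega$ we have $F'=F$. There we also have $\bar\chi/\chi(1)=\chi^\nu/d_\nu$, because these differ only on permutations whose orbit lengths are distinct and odd.

On $\Omega$, both $|F|$ and $|F'|$ are at most $n^{-(1+\varepsilon/2-o(1))n}$. So $\sum_{A_n}F'\bar\chi/\chi(1)$ differs from the sum in (11) by at most $n^{-(\varepsilon/2-o(1))n}$, and is nonzero. ∎

## 5. Arbitrarily many factors

Assume $0<\varepsilon<1$. Put $\delta=\varepsilon/40$ and $k_0=\lfloor n^{1-\delta}\rfloor$.

Covering is unaffected by twisting with the sign character. We may therefore discard one-dimensional factors and assume that every factor comes from a partition with $\lambda_1\ge\lambda_1'$. Put $k=n-\lambda_1$. Call the factor *sparse* if $k\le k_0$, and *dense* otherwise. Sparse factors are never halves.

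### 5.1. Merging dense factors

**Lemma 5.** *For large $n$ there is a function $y$ from irreducible $G$-modules to $[0,1]$ with the following properties.*

*(a) $y(V)\ge2(1-3\delta)a(V)$ if $V$ is dense.*

*(b) $y(V)\le2a(V)+o(1)$ for all $V$.*

*(c) Every tensor product of irreducibles $V_j$ has a constituent $V$ with*
$$y(V)\ge1-\exp\Big(-\sum_j y(V_j)\Big)-o(1).$$

*Proof.* Let $J\in\mathbb C[A_n]$ be the average of the 3-cycles moving $n$. Then
$$J=\frac{\big(\sum_{x<n}(x\ n)\big)^2-(n-1)}{(n-1)(n-2)} .$$
By the Jucys–Murphy eigenvalue formula, a uniformly random eigenvalue of $J$ on $S^\lambda$, counted with multiplicity, is
$$q=\frac{c^2-(n-1)}{(n-1)(n-2)}\in\Big[-\frac1{n-2},1\Big].$$
Here $c$ is the content of the box containing $n$ in a uniform standard tableau. Each half has the same distribution, since $(1\,2)$ commutes with $J$ and exchanges the halves. Define
$$N=\tfrac12\log(n-2),\qquad\phi(q)=-\tfrac12\log\max\Big(q,\frac1{n-2}\Big),\qquad y(V)=\mathbb E\phi(q)/N .$$

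The hook walk [GNW] samples the box $(i',j')$ containing $n$ by starting at a uniform box $u=(i,j)$ and moving only down and right. Put $\ell_u=\max(\lambda_i,\lambda_j')$. Since $\min(i',j')\le\sqrt n$, this coupling gives
$$\max(i,j)-\sqrt n\le|c|\le\ell_u-1.\tag{14}$$

(a) We have $q\le c^2/(n-1)^2\le(\ell_u/n)^2$. Thus
$$n\,\mathbb E\phi(q)\ge\sum_u\min\big(\log(n/\ell_u),N\big).$$
Put $E=\sum_u\log(n/\ell_u)$. Since $V$ is dense, $E\ge n\log(n/\lambda_1)\ge k>n^{1-\delta}$.

Boxes with $\ell_u\le n^{1/2-\delta}$ satisfy $i,j\le n^{1/2-\delta}$, so they contribute $o(E)$ to $E$. For every other box, $N\ge(1-2\delta)\log(n/\ell_u)$. Hence $n\,\mathbb E\phi(q)\ge(1-2\delta-o(1))E$.

Let $d$ be the side of the Durfee square. Assign each box to its row or column, whichever is longer, breaking ties arbitrarily. Only the first $d$ rows and columns are used, and their lengths sum to $n+d^2$. A standard tableau is determined by the set of entries assigned to each line. The multinomial theorem therefore gives $d_\lambda\le\prod_u(n+d^2)/\ell_u$, so $\log d_\lambda\le E+d^2$.

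Finally, $d^2=o(E)$. This is clear if $d\le n^{1/4}$. Otherwise it follows from $\log d_\lambda\ge d^2\log(d/2e)$, which comes from the hook formula for the Durfee square. This proves (a).

(b) By (14),
$$\max\Big(q,\frac1{n-2}\Big)\ge\frac{\max(c^2,n)}{2n^2}\ge\frac{\max(i,j)^2}{8n^2}.$$
So $n\,\mathbb E\phi(q)\le\sum_u\log(3n/\max(i,j))$.

On a principal hook with $h$ boxes, the $l$-th smallest value of $\max(i,j)$ is at least $l/2$. The product of these values is thus at least $(h/2e)^h$, while each box has hook length at most $h$. The hook formula now gives $\log d_\lambda\ge n\,\mathbb E\phi(q)-O(n)$.

(c) Let $P_j$ be an eigenprojection of $J$ on $V_j$, with eigenvalue $q_j$. It commutes with $A_{n-1}$, which acts transitively by conjugation on the 3-cycles moving $n$. So $\operatorname{tr}(P_j\gamma)=q_j\operatorname{tr}P_j$ for each such cycle $\gamma$. With $P=\bigotimes P_j$ and the diagonal action, we get
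$$\operatorname{tr}(PJ)/\operatorname{tr}P=\prod_j q_j .$$
We have $|q_j|\le e^{-2\phi(q_j)}$, and $\phi(q)$ dominates the convex function $-\frac12\log(q+2e^{-2N})$. Jensen's inequality yields
$$\frac{\operatorname{tr}(P\phi(J))}{\operatorname{tr}P}\ge-\tfrac12\log\Big(\prod_j q_j+2e^{-2N}\Big)\ge\min\Big(\sum_j\phi(q_j),N\Big)-1 .$$
Average over $P$ with weights proportional to $\operatorname{tr}P$. This makes the $q_j$ independent. Use $\min(\sum z_j,1)\ge1-\prod(1-z_j)$ for $z_j\in[0,1]$. The normalized trace of $\phi(J)/N$ on the tensor product is then at least $1-\prod(1-y(V_j))-1/N$. Some constituent attains at least this average. ∎

### 5.2. Proof of the covering assertion in Theorem A

Each irreducible has $a(V)\le\frac12$. After discarding factors we may assume
$$2+\varepsilon-o(1)\le\sum_i a(V_i)\le4 .$$

**Dense factors.** Keep those with $y\ge\delta$ as they are. Divide the others into groups with $\sum y\in[\delta,2\delta]$ and a remainder with $\sum y<\delta$. Discard the remainder, which has $\sum a\le\delta$ by Lemma 5(a).

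By Lemma 5, the product over each group has an irreducible constituent $V$ with
$$a(V)\ge\tfrac12(1-2\delta)\sum y\ge(1-5\delta)\sum a .$$
Replace the group by $V$. Every resulting factor has $a\ge\delta/3$, and the total of $a$ has not increased. So at most $12/\delta$ factors result.

**Passing to a subgroup.** If the sparse factors have $\sum k<17k_0\log n$, discard them all and put $m=n$ and $F_0=1$. Otherwise, reserve a subfamily with
$$17k_0\log n\le\sum k\le18k_0\log n,$$
and put $m=n-4k_0$. Since $d_\lambda\le n^k$, the discarded or reserved factors have $\sum a=o(1)$.

We claim that the product of the reserved factors has a matrix coefficient $F_0$ supported on $S_m$, with $F_0(e)=1$. Let $I=[n]\setminus[m]$. For each reserved $\lambda$, independently choose a uniform filling $T$ whose first $\lambda_2$ columns have all their entries in $I$. Let $X'$ be the set of these at most $2k$ entries. Let $X\subseteq X'$ be the set of $k$ entries below the first row. By (1),
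$$Y_T(\sigma)\ne0\quad\Longrightarrow\quad\sigma^{-1}X\subseteq X' .$$

For $x\in I$ and $z\ne x$, the event that $x\in X$ and $z\notin X'$ has probability at least $k/(8k_0)$. The probability that, for some pair $(x,z)$, this event fails for every reserved factor is at most $n^2n^{-17/8}<1$. Fix fillings for which no such pair exists. Then $F_0=\prod Y_T$ vanishes unless $\sigma$ fixes $I$ pointwise, as claimed.

**The remaining sparse factors.** Write such a factor as $\lambda=(n-k,\mu)$ with $\mu\vdash k$. Counting standard tableaux gives
$$n^{\delta k/2}\le\binom{n-k}k\le d_\lambda\le\frac{n^kd_\mu}{k!}.$$
Hence $\sum k\le8n/\delta$. Divide these factors into $O_\delta(1)$ groups, each with $K:=\sum k_j\le n/2$.

Fix a group $\lambda^j=(n-k_j,\mu^j)$. By Pieri's rule, every constituent of
$$M_j=\operatorname{Ind}_{S_{m-k_j}\times S_{k_j}}^{S_m}(1\boxtimes S^{\mu^j})$$
has shape contained in $\lambda^j$, because $m\le n-k_j$. It therefore occurs in the restriction of $S^{\lambda^j}$ to $S_m$.

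Let $D$ have components $(m-K),\mu^1,\mu^2,\dots$. Then $V_D$ is the summand of $\bigotimes M_j$ on which the inducing $k_j$-subsets are pairwise disjoint. So every constituent of $V_D$ occurs in the restriction of $\bigotimes S^{\lambda^j}$. Moreover,
$$\dim V_D=(m)_K\prod_j\frac{d_{\mu^j}}{k_j!}\ge e^{-O(n)}\prod_jd_{\lambda^j}.$$
Replace the group by $V_D$.

**Conclusion.** Let $G_m=G\cap S_m$. Replace each irreducible from the dense step by a constituent of its restriction to $G_m$. By Frobenius reciprocity this divides its dimension by at most $n^{4k_0}=n^{o(n)}$.

We now have $O_\delta(1)$ admissible $G_m$-modules. The logarithms of their dimensions sum to at least
$$\big((1-5\delta)(2+\varepsilon)-\delta-o(1)\big)n\log n\ge(2+\varepsilon/2)\,m\log m .$$
Their product covers by Proposition 4. Hence the product $V$ of all unreserved factors covers on restriction to $G_m$. Choose $F_1\in\mathcal F(V)$ whose restriction to $G_m$ is $\delta_e$. Then $F_0F_1=\delta_e$ on $G$, so the full tensor product covers. ∎

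## 6. Sharpness and Corollary B

**Sharpness of Theorem A.** We use the classical count for separating set systems; the exact covering number for $k=2$ is in [KV].

Fix $k$ and let $\lambda=(n-k,k)$. Then $S^\lambda$ lies in the permutation module on $k$-subsets. If its $t$-th power contains the sign representation, some $t$-tuple of $k$-subsets is fixed by no transposition. Distinct points then have distinct membership patterns. At most one point lies in no set, and at most $t$ points lie in exactly one. Counting incidences gives $tk\ge2n-2-t$, so
$$\operatorname{cn}(\lambda)\ge\frac{2(n-1)}{k+1}.$$
Since $\log d_\lambda\sim k\log n$, there are non-covering tensor powers of dimension $(n!)^{2k/(k+1)-o(1)}$. As $k$ is arbitrary, the exponent 2 is optimal for $S_n$. We do not claim that it is optimal for $A_n$.

**Proof of Corollary B.** (i) The preceding example gives the lower bound. For the upper bound, put $a=a(S^\lambda)\le\frac12$ and fix $\varepsilon>0$.

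If $a\le\varepsilon$, Theorem A gives $\operatorname{cn}(\lambda)\le\lceil(2+\varepsilon)/a\rceil$. If $a>\varepsilon$, the last assertion of Proposition 4 gives $\operatorname{cn}(\lambda)\le\lceil(\frac32+\varepsilon)/a\rceil$. In both cases $a\operatorname{cn}(\lambda)\le2+2\varepsilon$ for large $n$.

(ii) Theorem A and [LT, Theorem 8.5] leave finitely many simple groups. In each of them, a sufficiently high power of any nontrivial irreducible covers. A product of sufficiently large dimension repeats some nontrivial factor that often, so enlarging the constant handles these groups. ∎

**Sharpness of Theorem C.** Let $t,d\ge2$ and $n=d^t+d$, and let $\lambda\vdash n$ be the rectangle with $d$ rows. Then $(n/L(\lambda))^t\ge n/2^{t+1}$. However, $S^\lambda$ occurs in $(\mathbb C^d)^{\otimes n}$. By Schur–Weyl duality, every constituent of its $t$-th power has at most $d^t<n$ rows, so this power does not cover.

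## References

- [AR] A. Abdesselam, V. Rivasseau, *Trees, forests and jungles: a botanical garden for cluster expansions*, Lecture Notes in Physics 446 (1995); *Explicit fermionic tree expansions*, Lett. Math. Phys. 44 (1998).
- [BK] D. Brydges, T. Kennedy, *Mayer expansions and the Hamilton–Jacobi equation*, J. Stat. Phys. 48 (1987).
- [EL] P. Erdős, J. Lehner, *The distribution of the number of summands in the partitions of a positive integer*, Duke Math. J. 8 (1941).
- [FS] V. Féray, P. Śniady, *Asymptotics of characters of symmetric groups related to Stanley character formula*, Ann. of Math. 173 (2011).
- [GK] C. Gruber, H. Kunz, *General properties of polymer systems*, Comm. Math. Phys. 22 (1971).
- [GNW] C. Greene, A. Nijenhuis, H. Wilf, *A probabilistic proof of a formula for the number of Young tableaux of a given shape*, Adv. Math. 31 (1979).
- [HR] N. Harman, C. Ryba, *A tensor-cube version of the Saxl conjecture*, Algebr. Comb. 6 (2023).
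- [KV] R. Kundu, Velmurugan S, *Covering numbers of some irreducible characters of the symmetric group*, arXiv:2407.04054.
- [LST] M. Liebeck, A. Shalev, P. H. Tiep, *McKay graphs for alternating and classical groups*, arXiv:2007.10530.
- [LT] M. Larsen, P. H. Tiep, *Uniform character bounds for finite classical groups*, arXiv:2403.09046.
- [Mi] A. R. Miller, *Covering numbers for characters of symmetric groups*, arXiv:2301.05643.
- [OAI] OpenAI, *A cyclic polytabloid proof of Saxl's conjecture*, preprint, September 2026.
- [RS] Q. I. Rahman, G. Schmeisser, *Analytic Theory of Polynomials*, Oxford, 2002.
- [Se] M. Sellke, *Covering Irrep(Sₙ) with tensor products and powers*, arXiv:2004.05283.
- [Sl] Z. Slonim, *Kronecker coefficients of large degree and Littlewood–Richardson inequalities*, arXiv:2611.11593.
- [Te] L. Teyssier, *River ribbon tableaux and symmetric group characters*, arXiv:2610.18239.
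- [VK] A. Vershik, S. Kerov, *Asymptotic of the largest and the typical dimensions of irreducible representations of a symmetric group*, Funct. Anal. Appl. 19 (1985).
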